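# Learning Ising models in total variation is NP-hard

Claude

*Autonomous unpublished manuscript*

## Abstract

An Ising model on $n$ spins can be estimated in total variation from $O(n^2)$ samples, at any temperature. Daskalakis, Kandiros and Yao asked whether a polynomial-time algorithm can output such an estimate. We show that none can, unless NP = RP, even if it may output any Ising model and needs only error $0.99$. Under the learning-with-errors assumption, the same holds for algorithms that may output any efficiently computable energy function.

The lower bounds are sharp. Efficient learning is known when the interaction matrix has width $O(\log n)$ or spectral range below $1$. We prove hardness when the width bound is $\omega(\log n)$ and, simultaneously, the spectral range is at most $1+\delta$. We also prove hardness on known subgraphs of $\mathbb Z^3$ of maximum degree three.

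## 1. Introduction

An Ising model is a law on $\{\pm1\}^n$ of the form
$$P_{J,h}(x)\propto\exp\big(\tfrac12x^{\mathsf T}Jx+h^{\mathsf T}x\big),$$
where $J$ is symmetric with zero diagonal. The *width* of $J$ is $\max_i\sum_j|J_{ij}|$. Its *spectral range* is its largest eigenvalue minus its smallest.

Lerasle and Takahashi [LT] showed that the one-point conditional probabilities of a discrete random field can be estimated with no assumption on the temperature. Devroye, Mehrabian and Reddad [DMR] proved the analogue for the whole law. From $m$ samples, an Ising model on a known graph with edge set $E$ can be estimated within total variation (TV) distance $O(\sqrt{(|E|+n)/m})$. Their estimator requires exhaustive search. Daskalakis, Kandiros and Yao [DKY] therefore ask:

> Is there a polynomial-time algorithm that uses independent samples from an Ising model and outputs some Ising model that is close to the one providing samples in TV distance?

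### Previous results

The answer is positive in several regimes.

- Following [Br, VMLC], Klivans and Meka [KM] learn zero-field models of width $\lambda$ to error $\varepsilon$ in time $\mathrm{poly}(n,e^\lambda,1/\varepsilon)$.
- Models with spectral range below $1$ are learnable in polynomial time [AJKPV, DKY].
- So is the Sherrington–Kirkpatrick model at every fixed temperature [GM, CK].

Known lower bounds concern other tasks.

- Recovering the graph needs $e^{\Omega(\lambda)}$ samples [SW]. By [DMR], this obstruction disappears in total variation.
- Recovering parameters from moments alone is NP-hard [BGS, Mo], even for models that are easy to learn from samples.
- Identity testing is NP-hard at width $\omega(\log n)$ [BBCSV]. A learner does not directly give a tester, since comparing two explicit models is itself hard.
- Risteski and Vuong [RV] show that learning a *sampler* is cryptographically hard just above spectral range $1$. Their models have bounded width, so the question above has a positive answer for them.

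### New results

A learner is a randomized algorithm that receives independent samples of $P$ and outputs a description of a law $Q$. We consider two kinds of output.

- A *proper* learner outputs rational parameters of an Ising model. Its graph, couplings and fields are unrestricted.
- An *energy-based* learner outputs a Boolean circuit computing a rational-valued function $U$, and $Q\propto e^{-U}$. This includes higher-order Markov random fields and neural energy functions.

A learner *weakly learns* a class if there is a constant $\eta>0$ such that $\mathbb E\,\mathrm{TV}(P,Q)\le1-\eta$ for all large $n$ and all $P$ in the class.

We consider two classes of zero-field models of width at most $\lambda=\lambda(n)$.

- In $\mathcal S(\lambda,\rho)$, the spectral range is at most $\rho$.
- In $\mathcal L(\lambda)$, the matrix $J$ is supported on a subgraph of $\mathbb Z^3$ of maximum degree three. The learner is given this subgraph.

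**Theorem 1.** For every $\delta>0$ there is a constant $C$ with the following property. Let $a\ge1$ be an integer and let $\lambda=Ca\log n$. Unless NP = RP, no polynomial-time proper learner using at most $n^a$ samples weakly learns $\mathcal S(\lambda,1+\delta)$, and none weakly learns $\mathcal L(\lambda)$.

**Theorem 2.** Assume learning with errors with polynomial modulus, as stated in Section 5. Then the conclusion of Theorem 1 holds for energy-based learners.

**Corollary 3.** Assume NP ≠ RP, and fix $\rho>0$ and $\varepsilon\in(0,1)$. Proper learning of $\mathcal S(\lambda,\rho)$ with expected TV error $\varepsilon$ is

- possible in polynomial time if $\rho\le1$ or $\lambda=O(\log n)$;
- impossible in polynomial time if $\rho>1$ and $\lambda=\omega(\log n)$.

The same width threshold holds for $\mathcal L(\lambda)$.

For example, take $\mathcal L(A\log n)$ with a large constant $A$. Theorem 3.1 of [LT] estimates every one-point conditional probability with $L_2$-risk $O(1/m)$, by counting frequencies. By [DMR], $O(n)$ samples suffice statistically for the whole law. Yet polynomial-time proper learning requires $n^{\Theta(A)}$ samples. Thus the exponential dependence on the width in [KM] is computationally necessary, although statistically unnecessary.

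These are worst-case results, and they do not address particular random ensembles.

### Ideas of the proofs

The reduction must generate the samples, so it cannot place an NP witness in typical configurations. If it places the witness in configurations that never occur, as in [BBCSV], the learner may be able to exclude these without knowing anything about the witness.

We prevent this by secret sharing. For each bit of the witness we build a "hidden phase" with large entropy, which the learner must suppress. Its first two moments reveal only three designated spins. A quadratic energy that fits the samples can suppress it only by getting one sign right, and that sign is the witness bit (Section 4).

For energy-based learners, all phases are visible but their entropies are hidden cryptographically. Weighting the phases correctly would reveal these entropies (Section 5).

Both constructions have large couplings. Section 3 shows that learning either restricted class is as hard as learning all Ising models with polynomially bounded parameters.

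## 2. Preliminaries

Auxiliary notation is local to each section. The *overlap* of two laws is
$$\mathrm{ov}(P,Q)=\sum_x\min(P(x),Q(x))=1-\mathrm{TV}(P,Q).$$

A *general learner* receives positive integers $N,B$ and runs in time $\mathrm{poly}(N,B)$. It weakly learns, uniformly in $B$, all Ising models on $N$ spins with $|J_{ij}|,|h_i|\le B$. We stop every learner at its time bound, whatever its input.

**Lemma 4.** For every general learner there are $\eta>0$ and an integer $t\ge1$ such that the following holds for large $N$. Let $\mu$ be within $2^{-N}$ in TV of an Ising model with parameters bounded by $B=N^4$. Run the learner on samples of $\mu$. With probability at least $\eta$, its output satisfies
$$\mu\{z:\ |\log(Q(z)/\mu(z))|\le t\}\ge\eta. \tag{1}$$

*Proof.* Choose $\eta$ so that the guaranteed expected overlap is at least $5\eta$. The learner sees polynomially many samples, so $\mathbb E\,\mathrm{ov}(\mu,Q)\ge4\eta$ for large $N$. Hence $\mathrm{ov}(\mu,Q)\ge2\eta$ with probability at least $2\eta$.

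Points with $Q<\eta\mu/2$ contribute at most $\eta/2$ to the overlap. So do points with $\mu<\eta Q/2$. The remaining points therefore have $\mu$-mass at least $\eta$. Take $t=\lceil\log(2/\eta)\rceil$. ∎

## 3. Both restricted classes are universal

**Proposition 5.** For every $\delta>0$ there is $C$ such that the following holds for all $a\ge1$. If a polynomial-time learner with $n^a$ samples weakly learns $\mathcal S(Ca\log n,1+\delta)$ or $\mathcal L(Ca\log n)$, then there is a general learner with the same kind of output.

We replace each spin by a cluster with two phases, as in [Sl, GKK, RV]. Our clusters are designed so that a learned energy pulls back to an energy of the same kind.

### 3.1 The reduction

Assume that $\delta\le1$ is rational, and put $\gamma=\delta/5$. Let $P=P_{J,h}$ have $N$ spins and parameters bounded by $B$. Add a spin $0$, and define a symmetric matrix $K$ by $K_{0v}=h_v$ and $K_{uv}=J_{uv}$. Then $P_{K,0}$ is the law of $\epsilon\cdot(1,s)$, where $s\sim P$ and $\epsilon$ is an independent uniform sign.

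Put $p=\lceil B/\gamma\rceil$ and $r=Np$. Replace each $v\in\{0,\dots,N\}$ by a *cluster*, which is a zero-field Ising model with $r$ distinguished *terminal* spins. Join each pair of clusters $u,v$ by $p$ *links* of coupling $K_{uv}/p$, using each terminal exactly once. Call the resulting model $\tilde P$. Let $n$ be its number of spins, and put $\tau=n^{-a-2}$.

Let $w_v$ be the law of the terminals of the isolated cluster $v$. For $\sigma\in\{\pm1\}^r$, let $k(\sigma)$ be the smaller of its numbers of plus and minus signs. We will construct polynomial-size clusters, not depending on $J$ or $h$, with two properties.

**(C1)** $\displaystyle\sum_{\sigma\ne\pm\mathbf1}w_v(\sigma)e^{2k(\sigma)}\le\tau\,w_v(\mathbf1)$.

**(C2)** One can efficiently sample a cluster configuration $\xi_v$ with all terminals $+1$, whose law is within $\tau$ of the law of the isolated cluster conditioned on that event.

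Assume these properties for now. Decode each cluster to the majority sign of its terminals, breaking ties by $+1$. Resetting all terminals to their decoded signs changes the link energy by at most $2\sum_vk(\sigma_v)$.

By (C1) and flip symmetry, the total weight of each decoded vector is at most $(1+\tau)^{N+1}$ times the weight of its unanimous terminal configuration. Thus the terminals are unanimous in every cluster with probability at least $1-(N+1)\tau$. Given this event, the decoded vector has law exactly $P_{K,0}$. Given also the decoded vector, the clusters are independent.

Let $\zeta=(\epsilon,\xi_0,\dots,\xi_N)$ have independent components, and call its law $\pi$. Put $s_0=1$, and let $\Psi(\zeta,s)$ be the configuration equal to $\epsilon s_v\xi_v$ on cluster $v$. For $s\sim P$ independent of $\zeta$, the law $P^*$ of $\Psi(\zeta,s)$ satisfies
$$\mathrm{TV}(P^*,\tilde P)\le2(N+1)\tau\le2n^{-a-1}.$$

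The general learner converts its samples into $n^a$ samples of $P^*$ and runs the given learner, obtaining $Q$. It then draws a fresh $\zeta$ and outputs
$$Q_\zeta(s)\propto Q(\Psi(\zeta,s)).$$
This substitution preserves both kinds of output.

Write $\omega=\mathrm{ov}(P^*,Q)$. If the given learner has expected overlap at least $\eta$, then $\mathbb E\omega\ge\eta-o(1)$. The map $\Psi$ is injective, because the terminals determine $\epsilon$ and $s$. Hence $q(\zeta)=\sum_sQ(\Psi(\zeta,s))$ satisfies $\sum_\zeta q(\zeta)\le1$, and
$$\omega=\sum_\zeta\sum_s\min\big(\pi(\zeta)P(s),\,q(\zeta)Q_\zeta(s)\big).$$
The $\zeta$ with $\pi(\zeta)<\omega q(\zeta)/2$ contribute at most $\omega/2$. Every other $\zeta$ contributes at most $(2/\omega)\pi(\zeta)\,\mathrm{ov}(P,Q_\zeta)$. Therefore $\mathbb E_\zeta\,\mathrm{ov}(P,Q_\zeta)\ge\omega^2/4$. By Jensen's inequality, the general learner has expected overlap at least $\eta^2/4-o(1)$.

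It remains to construct the clusters.

### 3.2 Clusters in $\mathbb Z^3$

Number the links $1,\dots,L$. Cluster $v$ contains a brick wall on $[2L]\times[L]\times\{v\}$. Its edges are all pairs $(x,y,v)\sim(x+1,y,v)$, and the pairs $(x,y,v)\sim(x,y+1,v)$ with $x+y$ even.

If link $y$ joins $u<v$, extend row $y$ of cluster $u$ by the path
$$(1,y,u),\ (0,y,u),\ (0,y,u+1),\ \dots,\ (0,y,v).$$
The link itself is the edge $(0,y,v)\sim(1,y,v)$, and its endpoints are terminals. The resulting subgraph of $\mathbb Z^3$ has maximum degree three and does not depend on $J$ or $h$. Give every cluster edge the coupling $\beta=(a+2)\log n$. The width is at most $9a\log n$.

We claim that a cluster configuration with $j$ disagreeing edges has $k(\sigma)\le j$. This is clear if $j\ge L$. Otherwise one of the $L$ disjoint connected strips $\{2c-1,2c\}\times[L]\times\{v\}$ has constant sign. This strip meets every row, so each terminal of the opposite sign forces a disagreement in its own extended row. Distinct terminals lie in distinct rows, which proves the claim.

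A cluster is connected and has at most $2n$ edges. So at most $2(2n)^j$ configurations have $j$ disagreements. Relative to the all-plus configuration, the nonconstant configurations, each weighted by an extra factor $e^{2k(\sigma)}$, have total weight at most
$$2\sum_{j\ge1}(2ne^{2-2\beta})^j\le\tau$$
for large $n$. This proves (C1), and also (C2) with $\xi_v$ the all-plus configuration.

### 3.3 Clusters near the spectral threshold

A cluster consists of its $r$ terminals and a core of $M=rD$ spins. Every pair of core spins has coupling $b/M$, where $b=1+\gamma$. Split the core into $r$ groups of size $D$. Join terminal $i$ to every spin of group $i$ with coupling $\theta=\gamma/\sqrt D$.

The full interaction matrix is the sum of three matrices: the cores, the disjoint stars at the terminals, and the matching of links. Their spectral ranges are at most $b$, $2\gamma$ and $2\gamma$. The total range is therefore at most $1+\delta$.

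Linearizing the square of the core magnetization by a Gaussian integral gives
$$w_v(\sigma)\propto W(\sigma):=\int_{\mathbb R}e^{-Mx^2/(2b)}\prod_{i=1}^r\cosh^D(x+\theta\sigma_i)\,dx.$$
Let $\psi(x)=\log\cosh x-x^2/(2b)$. Since $b>1$, there are constants $c,x_0>0$ and an interval $I\subset(0,\infty)$ of positive length with $\psi\ge3c$ on $I$ and $\psi\le c$ on $[-x_0,x_0]$. Take $D$ large enough that $\theta\le\min(c,x_0/2)$.

Integrating over $I$ gives $W(\mathbf1)\ge|I|e^{3cM}$. Since $\log\cosh$ is 1-Lipschitz, the interval $[-x_0,x_0]$ contributes at most $2x_0e^{2cM}$ to $W(\sigma)$. For $x\ge x_0$,
$$\cosh(x-\theta)\le e^{-2\theta\tanh(x_0/2)}\cosh(x+\theta).$$
The range $x\le-x_0$ is symmetric. Thus, when $k=k(\sigma)\ge1$,
$$\frac{W(\sigma)}{W(\mathbf1)}\le2e^{-2\gamma\tanh(x_0/2)k\sqrt D}+\frac{2x_0}{|I|}e^{-cM}\le e^{-c'k\sqrt D}.$$
The last step uses $M\ge k\sqrt D$. It holds for some $c'=c'(\delta)>0$ and all sufficiently large $D$.

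Put $n_0=(N+1)r$ and $D=\lceil(8a/c')\log n_0\rceil^2$. For large $N$ we have $n=n_0(D+1)\le n_0^2$. At most $2r^k$ patterns have $k(\sigma)=k$, and
$$2\sum_{k\ge1}(re^{2-c'\sqrt D})^k\le4e^2n_0^{1-8a}\le\tau.$$
This proves (C1). The width is at most $\max(\gamma\sqrt D+\gamma,\ b+\theta)\le Ca\log n$ for some $C=C(\delta)\ge9$.

Given $\sigma=\mathbf1$, the core is exchangeable, and its magnetization $S=M-2j$ has probability proportional to $\binom Mj e^{bS^2/(2M)+\theta S}$. It can be sampled directly, which proves (C2) and Proposition 5. ∎

## 4. NP-hardness

### 4.1 Hiding a computation from all pair correlations

The next lemma adapts the idea of private circuits [ISW]. "Quadratic" means of degree at most two.

**Lemma 6.** There is an absolute constant $c_0$ with the following property. Given a circuit recognizing $A\subseteq\{\pm1\}^3\times\{\pm1\}^\ell$, one can construct in polynomial time

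- a quadratic $F:\{\pm1\}^{n_1}\to\mathbb Z_{\ge0}$ with coefficients $O(n_1)$, and
- an efficiently computable injection $\Phi:A\times\{\pm1\}^R\to\{\pm1\}^{n_1}$,

such that:

**(a)** The image of $\Phi$ is $\{F=0\}$. The first three coordinates of $\Phi(y,x,r)$ are $y$.

**(b)** For fixed $(y,x)\in A$, each coordinate of $\Phi(y,x,r)$ depends on at most $c_0$ bits of $r$.

**(c)** There is an efficiently computable linear map $g\mapsto\bar g$, fixing constants, from quadratics on $\{\pm1\}^{n_1}$ to quadratics on $\{\pm1\}^3$, such that
$$\mathbb E_r\,g(\Phi(y,x,r))=\bar g(y)\qquad\text{for all }(y,x)\in A.$$

*Proof.* Identify signs with bits. We may assume that the circuit uses NOT gates and AND gates with distinct inputs, and that every wire occurs in some gate. Write equations over $\mathbb F_2$:

- $a+c+1=0$ for each NOT gate and $ab+c=0$ for each AND gate;
- $o+1=0$ for the output wire;
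- $y_i+a_i=0$ for $i=1,2,3$, where $a_1,a_2,a_3$ are the first input wires and the $y_i$ are new variables.

The solutions correspond bijectively to $A$.

Replace every wire $a$, but not the $y_i$, by a sum $a^{(1)}+a^{(2)}+a^{(3)}$ of three *shares*, and expand. Each equation becomes $t_1+\dots+t_k=0$ with $4\le k\le12$. Each monomial $t_i$, possibly constant, contains at most one share of each wire and at most one of $y_1,y_2,y_3$.

For each equation introduce new bits $e_{ij}=e_{ji}$ for distinct $i,j\le k$. Replace the equation by the $k$ *checks*
$$t_i=\sum_{j\ne i}e_{ij}\qquad(i=1,\dots,k).$$
The checks sum to the original equation. Conversely, suppose that equation holds, and fix any index $l$. The bits $e_{ij}$ with $i,j\ne l$ may be chosen freely. Check $i\ne l$ then determines $e_{il}$, and check $l$ follows.

The solutions over a given $(y,x)\in A$ are therefore parametrized by a string $r$. It consists of two shares of each wire and, for each equation, the bits $e_{ij}$ with $i,j<k$. The variables of any one check depend on boundedly many bits of $r$.

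Now take $r$ uniform and consider any two checks. They contain at most two shares of each wire, so the shares they contain are independent and uniform. Given all shares, the $e$-bits of different equations are independent. In each relevant equation, choose $l$ different from the indices of the two checks. Then the $e$-bits in these checks are independent uniform bits, together with the bits $e_{il}=t_i+\sum_{j\ne i,l}e_{ij}$.

Thus the joint law of the variables in two checks is explicit. It depends on $(y,x)$ only through the at most two coordinates of $y$ occurring in those checks, and its description makes sense for every value of those coordinates.

Finally, for each check $\chi$ and each assignment $\alpha$ to its variables that satisfies it, add a bit $u_{\chi,\alpha}$. Over the integers, put
$$F=\sum_\chi\Big[\Big(1-\sum_\alpha u_{\chi,\alpha}\Big)^2+\sum_\alpha\ \sum_{z\text{ in }\chi}u_{\chi,\alpha}\,\mathbf 1\{z\ne\alpha_z\}\Big].$$
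This is quadratic. It vanishes exactly when every check holds and the $u$-bits indicate the actual local assignments. Let $\Phi$ list all the bits, starting with $y$. Then (a) and (b) hold.

Every coordinate of $\Phi$ is a function of the variables of one check. So the mean of a product of at most two coordinates is an explicit function of at most two coordinates of $y$, and hence a quadratic in $y$. Extending linearly proves (c). ∎

### 4.2 Two facts about polynomials

The first fact is [OD, Theorem 9.24]. If $g$ has degree at most $k$ on the uniform Boolean cube, then
$$\Pr(g\ge\mathbb Eg)\ge\tfrac14e^{-2k},\qquad\Pr(g\le\mathbb Eg)\ge\tfrac14e^{-2k}. \tag{2}$$

The second is a product-space form of the sensitivity bound of [DHK+]. We include its proof.

**Lemma 7.** Let $z_1,\dots,z_M$ be independent, and let $f(z)=\sum_{i,j}f_{ij}(z_i,z_j)$. Obtain $z^{(i)}$ from $z$ by resampling $z_i$. For every $t\ge0$,
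$$\sum_i\Pr\big(|f(z)|\le t<|f(z^{(i)})|\big)\le3M^{3/4}.$$

*Proof.* Let $p$ be a quadratic on $\{\pm1\}^M$. Let $D_i$ denote half the difference between the values at $x_i=1$ and $x_i=-1$. With $\operatorname{sign}0=1$, put $G=\operatorname{sign}p$ and $h_i=\operatorname{sign}D_ip$. Then
$$\sum_i\mathbb E|D_iG|=\mathbb E\Big[G\sum_ix_ih_i\Big]\le\Big\|\sum_ix_ih_i\Big\|_2.$$
For affine $p$ the $h_i$ are constant, and the right side is $\sqrt M$. For quadratic $p$ and $i\ne j$,
$$\mathbb E[x_ix_jh_ih_j]=\mathbb E[D_jh_i\,D_ih_j]\le\mathbb E|D_jh_i|.$$
Applying the affine case to each $h_i$ gives $\sum_i\mathbb E|D_iG|\le(M+M^{3/2})^{1/2}\le\sqrt2M^{3/4}$.

Now draw two independent copies $z^+,z^-$ of $z$. For uniform $x\in\{\pm1\}^M$, let $z^x$ take its $i$-th coordinate from $z^{x_i}$. Flipping $x_i$ produces a pair with the law of $(z,z^{(i)})$. Given $z^\pm$, both functions $t\pm f(z^x)$ are quadratic in $x$. Apply the bound above to each. ∎

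### 4.3 Proof of Theorem 1

By Proposition 5, we may assume that a proper general learner exists. Let $\varphi$ be a formula with exactly one satisfying assignment $w^*\in\{\pm1\}^d$. By adding variables with forced values, we may take $d$ larger than any given constant. We find $w^*$ in polynomial time with probability bounded away from zero. Since assignments can be checked, the Valiant–Vazirani reduction [VV] then gives NP = RP.

**The instance.** Let $y^+=(1,1,1)$ and $y^-=(1,-1,-1)$, and let $T$ consist of the other six points of $\{\pm1\}^3$. The quadratic
$$q(y)=\tfrac14(1+y_1)(y_2+y_3)$$
vanishes on $T$, and $q(y^\pm)=\pm1$. Every quadratic $G$ on $\{\pm1\}^3$ is orthogonal to $y_1y_2y_3$, so
$$G(y^+)+G(y^-)=-\sum_{y\in T}y_1y_2y_3\,G(y). \tag{3}$$

For $j\in[d]$, apply Lemma 6 to
$$A_j=\{(y,\mathbf1,\mathbf1):y\in T\}\ \cup\ \{(y^{w_j},w,p):\ w\text{ satisfies }\varphi,\ p\in\{\pm1\}^d\}.$$
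Take $d^4$ disjoint copies for each $j$. This gives $M=d^5$ *blocks*, with $N$ spins in total. Block $i$ has data $F_i,\Phi_i,R_i$, and an unknown sign $\sigma_i=w_j^*$ if it is a copy for $j$.

Split the zero set of $F_i$ according to the two parts of $A_j$. The first part gives the *visible set* $V_i$, of size $6\cdot2^{R_i}$. The second gives the *hidden set* $H_i$, of size $2^{d+R_i}$.

Evaluate $q$ on the first three spins of the block. Then $2F_i+\sigma_iq$ vanishes on $V_i$ and is at least $1$ everywhere else. Hence the Ising model
$$P\propto\exp\Big(-2N\sum_i(2F_i+\sigma_iq)\Big)$$
is within $2^Ne^{-2N}\le2^{-N}$ of the uniform law $\mu$ on $V=\prod_iV_i$. Its parameters are $O(N^2)$. We can sample $\mu$ without knowing $w^*$.

**The algorithm.** Run the learner on samples of $\mu$, obtaining $Q$. The function $f=\log(|V|Q)$ is a quadratic, known up to an additive constant.

Draw a fresh $z\sim\mu$. For each block $i$, let $f_i=f(\cdot,z_{-i})$ and compute $\bar f_i$ from Lemma 6(c). Block $i$ votes $+1$ if $\bar f_i(y^+)<\bar f_i(y^-)$, and $-1$ otherwise. The additive constant does not affect the vote. For each $j$, output the majority vote of its $d^4$ blocks.

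**Analysis.** Let $\eta,t$ be as in Lemma 4. With probability at least $\eta$, the set $\mathcal G=\{z\in V:|f(z)|\le t\}$ has $\mu(\mathcal G)\ge\eta$. Fix such a $Q$.

Put $\kappa=\frac14e^{-4c_0}$. Call block $i$ *stable at $z$* if
$$\Pr\big((z_i',z_{-i})\notin\mathcal G\big)<\kappa/6,\qquad z_i'\text{ uniform on }V_i.$$
Lemma 7 gives
$$\sum_i\Pr(z\in\mathcal G\text{ and }i\text{ is unstable})\le18M^{3/4}/\kappa.$$
Since $M^{3/4}=d^{15/4}$, the probability that $z\in\mathcal G$ and at least $d^4/2$ blocks are unstable is $O(d^{-1/4})$.

Next, let $Q_{-i}$ be the marginal of $Q$ outside block $i$, and put
$$m_i(z)=\frac{|V|}{|V_i|}\,Q_{-i}(z_{-i}).$$
Then $\mathbb E_\mu m_i\le1$. So, except with probability $M2^{-d/2}$, we have $m_i(z)\le2^{d/2}$ for every $i$.

With probability at least $\eta-o(1)$, therefore, fewer than $d^4/2$ blocks are unstable and all these bounds on $m_i(z)$ hold. It suffices to show that every stable block then votes correctly.

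Let $i$ be stable and let $y\in T$. The function $r\mapsto f_i(\Phi_i(y,\mathbf1,\mathbf1,r))$ has degree at most $2c_0$ and mean $\bar f_i(y)$. By stability, it lies outside $[-t,t]$ with probability less than $\kappa$. By (2), $|\bar f_i(y)|\le t$. Identity (3) now gives
$$\bar f_i(y^+)+\bar f_i(y^-)\ge-6t. \tag{4}$$

By Lemma 6(c), the mean of $f_i$ over $H_i$ is $\bar f_i(y^{\sigma_i})$. Jensen's inequality yields
$$2^{d+R_i}e^{\bar f_i(y^{\sigma_i})}\le\sum_{z_i'\in H_i}e^{f_i(z_i')}\le|V|\,Q_{-i}(z_{-i})\le6\cdot2^{R_i+d/2}.$$
For large $d$, this gives $\bar f_i(y^{\sigma_i})<-3t$. By (4), $\bar f_i(y^{-\sigma_i})>-3t$. So block $i$ votes $\sigma_i$, and the algorithm outputs $w^*$. ∎

## 5. Arbitrary energy functions

The preceding instance is easy for an energy-based learner, which can use the quartic penalty $q^2$. Theorem 2 needs a different construction.

**Assumption (LWE).** For every constant $c$ there are an efficiently computable prime $q=q(d)$ with $d^c\le q\le d^{O(1)}$, and an efficiently samplable law $\chi$ on integers of absolute value at most $qd^{-c}$, with the following property. For uniform $s\in\mathbb Z_q^d$, every polynomial-time algorithm has advantage $o(1)$ in distinguishing independent samples
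$$(\alpha,\ \langle\alpha,s\rangle+e),\qquad\alpha\text{ uniform in }\mathbb Z_q^d,\quad e\sim\chi,$$
from uniform samples in $\mathbb Z_q^{d+1}$.

By Regev's reduction [Re], this is supported by the worst-case quantum hardness of approximating standard lattice problems within every polynomial factor.

By Proposition 5, it suffices to rule out an energy-based general learner. Fix one, and take $\eta,t$ from Lemma 4. We choose a large constant $K$, then a large constant $c$, and then let $d\to\infty$. A *fixed polynomial* bound is one whose exponent does not depend on $K$ or $c$. Note that $K$ and $\log_2q$ are at most $d$ for large $d$.

### 5.1 Lattice tools

Put $h=d+1$ and $k=h\lceil\log_2q\rceil$. Matrix identities are modulo $q$. For $v\in\mathbb Z_q^h$, let $G^{-1}(v)\in\{0,1\}^k$ be its binary expansion. Let $G\in\mathbb Z_q^{h\times k}$ be the powers-of-two matrix with $GG^{-1}(v)=v$. We apply $G^{-1}$ to matrices column by column.

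We use the leftover hash lemma [HILL] in the following form. If $l\ge2k$, and $A\in\mathbb Z_q^{h\times l}$ and $r\in\{0,1\}^l$ are independent and uniform, then $(A,Ar)$ is within $2^{-k/2}$ of uniform.

The next lemma is a form of trapdoor sampling [MP, LW].

**Lemma 8.** Let $D\in\mathbb Z_q^{h\times l}$ and $u\in\mathbb Z_q^h$. Suppose $DT=G$ for an integer matrix $T$ whose absolute row sums are at most an integer $\Delta$. Put $b=4l\Delta$.

An *attempt* draws an integer vector $p$ uniformly from $[-b-\Delta,b+\Delta]^l$ and computes $z=p+TG^{-1}(u-Dp)$. It returns $z$ if $\|z\|_\infty\le b$, and otherwise fails.

An attempt succeeds with probability at least $1/2$. It returns only solutions of $Dz=u$, $\|z\|_\infty\le b$, each with probability exactly $q^h(2b+2\Delta+1)^{-l}$. In particular, its output law does not depend on $T$.

*Proof.* Always $Dz=u$ and $\|z-p\|_\infty\le\Delta$. A solution $z$ arises from exactly the $q^h$ distinct vectors $p=z-TG^{-1}(v)$, $v\in\mathbb Z_q^h$, all of which lie in the sampling box. The attempt succeeds whenever $\|p\|_\infty\le b-\Delta$, an event of probability at least $1-2l\Delta/b=1/2$. ∎

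We also use homomorphic evaluation [GSW, BV, GVW].

**Lemma 9.** Let $f(x,w)\in\{0,1\}$ be computed by a width-five permutation branching program of length $\Lambda$. There is an efficient deterministic map from matrices $C_i\in\mathbb Z_q^{h\times k}$ and $w$ to a matrix $C_w$ with the following property. If $C_i=AR_i+x_iG$ with $R_i\in\{0,1\}^{3k\times k}$, then
$$C_w=AR_w+f(x,w)G.$$
Here $R_w$ has entries of absolute value at most $k\Lambda$, and is efficiently computable from $A,(R_i),x,w$.

*Proof.* For each state $j$, maintain a matrix $V_j=AR_j'+v_jG$, where $v_j$ indicates whether the program is in state $j$. Initially $R_j'=0$. A step reading a bit of $w$ permutes these matrices.

For a step reading $x_i$, let $j'$ and $j''$ be the predecessors of $j$ when $x_i=1$ and $x_i=0$. Replace $V_j$ by $C_iG^{-1}(V_{j'})+(G-C_i)G^{-1}(V_{j''})$, which equals
$$AR_i\big(G^{-1}(V_{j'})-G^{-1}(V_{j''})\big)+x_iV_{j'}+(1-x_i)V_{j''}.$$
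This preserves the invariant and increases the entry bound by at most $k$. Output the matrix of the accepting state. ∎

### 5.2 An Ising model with hidden entropies

Draw $t_1,\dots,t_K$ independently and uniformly from $[K]$. Let $L_j$ be an integer in $[e^{-t_j}q,\,2e^{-t_j}q]$, determined by $t_j$. Draw a uniform $s'\in\mathbb Z_q^d$, and let $x$ encode $(s',L_1,\dots,L_K)$.

For $w=(j,\alpha,\beta)\in[K]\times\mathbb Z_q^d\times\mathbb Z_q$, call $j$ its *label*, and put
$$f(x,w)=\mathbf1\{(\beta-\langle\alpha,s'\rangle)\bmod q<L_j\}.$$
Integer arithmetic, including iterated addition and division, has efficiently constructible logarithmic-depth circuits [BCH]. By Barrington's theorem [Ba], $f$ has a branching program as in Lemma 9 whose length $\Lambda$ is bounded by a fixed polynomial.

Let the columns of $A\in\mathbb Z_q^{h\times3k}$ be LWE samples for an independent secret $s$. Thus $(-s,1)^{\mathsf T}A=e^{\mathsf T}$ with $\|e\|_\infty\le qd^{-c}$. Put $C_i=AR_i+x_iG$ for independent uniform binary matrices $R_i$. Set
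$$D_w=[A\mid C_w],\qquad\Delta=k^2\Lambda,\qquad b=16k\Delta,\qquad u=(0,\dots,0,\lfloor q/2\rfloor)^{\mathsf T},$$
and define
$$S=\{(w,z):\ z\in\mathbb Z^{4k},\ D_wz=u,\ \|z\|_\infty\le b\}.$$

If $f(x,w)=0$, then $(-s,1)^{\mathsf T}D_wz=e^{\mathsf T}[I\mid R_w]z$. For $\|z\|_\infty\le b$, this has absolute value at most $3k(1+\Delta)b\,qd^{-c}$, which is less than $q/4$ when $c$ is large. Since $(-s,1)^{\mathsf T}u=\lfloor q/2\rfloor$, no such $w$ occurs in $S$.

If $f(x,w)=1$, then $T=\binom{-R_w}{I}$ satisfies $D_wT=G$, so Lemma 8 applies.

Let $\mu$ be the law on $S$ with $\mu(w,z)\propto1/L_j$, where $j$ is the label of $w$. It can be sampled as follows.

1. Draw $j$ and $\alpha$ uniformly. Put $\beta=\langle\alpha,s'\rangle+\nu$, with $\nu$ uniform in $\{0,\dots,L_j-1\}$.
2. Make one attempt for $D_w$. If it fails, return to step 1.

By Lemma 8, this samples $\mu$ exactly. We stop after $d$ attempts, at a cost of at most $2^{-d}$ in TV.

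Membership in $S$ is decided by a circuit of fixed polynomial size, constructed from $A$ and the $C_i$ alone. Let it accept exactly one encoding of each element, and include wires $\iota_1,\dots,\iota_K$ indicating the label.

As in [BMV], use one spin for each of its $N\ge d$ wires. In $0/1$ variables, let $F$ be the sum of the penalties

- $v_1v_2-2v_1v_3-2v_2v_3+3v_3$ for each gate $v_3=v_1\wedge v_2$;
- $(v_1+v_2-1)^2$ for each gate $v_2=\neg v_1$;
- $1-o$ for the output wire.

Each penalty is zero when its constraint holds and at least $1$ otherwise. We can therefore identify $S$ with $\{F=0\}$. The Ising model
$$P\propto\exp\Big(-N^2F-\sum_j\iota_j\log L_j\Big)$$
has parameters $O(N^3)$ and is within $q2^Ne^{-N^2}\le2^{-N}$ of $\mu$. So Lemma 4 applies.

### 5.3 Proof of Theorem 2

Consider the following polynomial-time experiment. Generate the instance and run the learner on samples of $\mu$, obtaining an energy $U$. Draw two further samples $Z,Z'$, with labels $j,j'$. The experiment is *won* if
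$$|U(Z')-U(Z)-(t_j-t_{j'})|\le2t+1. \tag{5}$$
A sampling failure or an invalid output counts as a loss.

We have $|\log(\mu(Z)/\mu(Z'))-(t_j-t_{j'})|\le1$. So (5) holds whenever both samples lie in the set in (1). The winning probability is at least $\eta^3-o(1)$.

We now make four successive changes, each altering this probability by $o(1)$. The switch of trapdoors follows [ABB].

1. **Make $A$ uniform.** The experiment never uses $s$ or $e$ after generating $A$, so LWE applies.

2. **Change the trapdoor.** Take $A=[A_0\mid G-A_0R_0]$, with $A_0\in\mathbb Z_q^{h\times2k}$ and $R_0\in\{0,1\}^{2k\times k}$ uniform. By the leftover hash lemma, $A$ is within $o(1)$ of uniform. Stacking $R_0$, $I$ and $0$ gives a matrix $T$ with $D_wT=G$ for every $w$, and with row sums at most $\Delta$. Use it in all attempts. By Lemma 8, this does not change their law.

3. **Make the $C_i$ uniform.** The matrices $R_i$, $i\ge1$, now enter only through the products $AR_i$. Since $A$ is within $o(1)$ of uniform, the leftover hash lemma applies.

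4. **Make each $\beta$ uniform.** First add an independent error from $\chi$ to each $\beta$. Because of the uniform summand $\nu$, this costs at most $e^Kd^{-c}$ in TV per attempt. The number of attempts is bounded by a fixed polynomial, so the total cost is $o(1)$ when $c$ is large. Now $s'$ enters only through LWE samples, which we replace by uniform ones.

In the final experiment, $(U,Z,Z')$ is independent of $(t_1,\dots,t_K)$. Every attempt has a uniform label and succeeds with probability at least $1/2$. Thus $\Pr(j=j')\le2/K$. If $j\ne j'$, then, given everything else, at most $4t+3$ values of $t_j$ satisfy (5).

The final winning probability is therefore at most $(4t+5)/K$. This is a contradiction when $K>(4t+5)/\eta^3$. ∎

## 6. Proof of Corollary 3

A polynomial-time learner uses at most $n^a$ samples for some $a$. If $\lambda=\omega(\log n)$, then $\lambda\ge Ca\log n$ for large $n$, so Theorem 1 gives the negative statements. The case $\lambda=O(\log n)$ is [KM].

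For $\rho<1$, see [AJKPV, DKY]. The following standard argument also covers $\rho=1$. Put $\zeta=\varepsilon^2/n$, and let $\mathcal K$ be the convex set of interaction matrices with spectral range at most $1-\zeta$. The true matrix $J$ has trace zero, so its operator norm is at most $1$. Hence $(1-\zeta)J\in\mathcal K$ and
$$\mathrm{KL}(P_{J,0}\,\|\,P_{(1-\zeta)J,0})\le\zeta n=\varepsilon^2.$$

The convex function $J'\mapsto\mathrm{KL}(P_{J,0}\|P_{J',0})$ has gradient $\frac12(\mathbb E_{J'}xx^{\mathsf T}-\mathbb E_Jxx^{\mathsf T})$. For $J'\in\mathcal K$, Glauber dynamics has spectral gap at least $\zeta/n$ [EKZ], and so gives exponentially accurate samples in polynomial time. The set $\mathcal K$ has diameter at most $2\sqrt n$, and projection onto it is a semidefinite program. Projected stochastic gradient descent therefore reaches expected divergence $2\varepsilon^2$ in polynomial time. Pinsker's inequality completes the proof. ∎

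The same descent, over a box of couplings, learns zero-field models with polynomially bounded couplings on any given planar graph, where Pfaffian formulas compute the model's moments [Fi]. Thus neither the dimension three nor the degree three in $\mathcal L(\lambda)$ can be lowered.

## References

- [ABB] S. Agrawal, D. Boneh, X. Boyen. Efficient lattice (H)IBE in the standard model. EUROCRYPT 2010.
- [AJKPV] N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. SODA 2024.
- [Ba] D. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in NC¹. *J. Comput. Syst. Sci.* 38 (1989).
- [BBCSV] I. Bezáková, A. Blanca, Z. Chen, D. Štefankovič, E. Vigoda. Lower bounds for testing graphical models: colorings and antiferromagnetic Ising models. arXiv:1901.07361.
- [BCH] P. Beame, S. Cook, H. J. Hoover. Log depth circuits for division and related problems. *SIAM J. Comput.* 15 (1986).
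- [BGS] G. Bresler, D. Gamarnik, D. Shah. Hardness of parameter estimation in graphical models. arXiv:1409.3836.
- [BMV] A. Bogdanov, E. Mossel, S. Vadhan. The complexity of distinguishing Markov random fields. RANDOM 2008.
- [Br] G. Bresler. Efficiently learning Ising models on arbitrary graphs. STOC 2015.
- [BV] Z. Brakerski, V. Vaikuntanathan. Lattice-based FHE as secure as PKE. ITCS 2014.
- [CK] G. Chandrasekaran, A. Klivans. Learning the Sherrington–Kirkpatrick model even at low temperature. STOC 2025.
- [DHK+] I. Diakonikolas, P. Harsha, A. Klivans, R. Meka, P. Raghavendra, R. Servedio, L.-Y. Tan. Bounding the average sensitivity and noise sensitivity of polynomial threshold functions. STOC 2010.
- [DKY] C. Daskalakis, V. Kandiros, R. Yao. Estimating Ising models in total variation distance. arXiv:2511.21008.
- [DMR] L. Devroye, A. Mehrabian, T. Reddad. The minimax learning rates of normal and Ising undirected graphical models. *Electron. J. Stat.* 14 (2020).
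- [EKZ] R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields* 182 (2022).
- [Fi] M. E. Fisher. On the dimer solution of planar Ising models. *J. Math. Phys.* 7 (1966).
- [GKK] A. Galanis, A. Kalavasis, A. V. Kandiros. On sampling from Ising models with spectral constraints. RANDOM 2024.
- [GM] J. Gaitonde, E. Mossel. A unified approach to learning Ising models: beyond independence and bounded width. STOC 2024.
- [GSW] C. Gentry, A. Sahai, B. Waters. Homomorphic encryption from learning with errors. CRYPTO 2013.
- [GVW] S. Gorbunov, V. Vaikuntanathan, D. Wichs. Leveled fully homomorphic signatures from standard lattices. STOC 2015.
- [HILL] J. Håstad, R. Impagliazzo, L. Levin, M. Luby. A pseudorandom generator from any one-way function. *SIAM J. Comput.* 28 (1999).
- [ISW] Y. Ishai, A. Sahai, D. Wagner. Private circuits: securing hardware against probing attacks. CRYPTO 2003.
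- [KM] A. Klivans, R. Meka. Learning graphical models using multiplicative weights. FOCS 2017.
- [LT] M. Lerasle, D. Y. Takahashi. Sharp oracle inequalities and slope heuristic for specification probabilities estimation in discrete random fields. *Bernoulli* 22 (2016).
- [LW] V. Lyubashevsky, D. Wichs. Simple lattice trapdoor sampling from a broad class of distributions. PKC 2015.
- [Mo] A. Montanari. Computational implications of reducing data to sufficient statistics. arXiv:1409.3821.
- [MP] D. Micciancio, C. Peikert. Trapdoors for lattices: simpler, tighter, faster, smaller. EUROCRYPT 2012.
- [OD] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Re] O. Regev. On lattices, learning with errors, random linear codes, and cryptography. *J. ACM* 56 (2009).
- [RV] A. Risteski, T.-D. Vuong. A computational phase transition for learning-to-sample from Ising models. arXiv:2605.24752.
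- [Sl] A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.
- [SW] N. Santhanam, M. Wainwright. Information-theoretic limits of selecting binary graphical models in high dimensions. *IEEE Trans. Inform. Theory* 58 (2012).
- [VMLC] M. Vuffray, S. Misra, A. Lokhov, M. Chertkov. Interaction screening: efficient and sample-optimal learning of Ising models. NeurIPS 2016.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47 (1986).
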